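\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\parag}[1]{\vspace{2mm}\noindent{\bf #1} }
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Polynomially Superlinear Constructions for\\ Parametric Minimum Spanning Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct graphs with $n$ vertices, $m$ edges and linearly varying edge weights whose minimum spanning tree changes $\Omega(mn^{1/100})$ times. The previous lower bound was $\Omega(m\log n)$, and it was open whether the number of changes is always near-linear. A second construction gives new lower bounds for planar graphs and for parametric bottleneck paths.
\end{abstract}

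\section{Introduction}

In a \textit{parametric graph}, each edge has a weight $ax+b$ that depends on a real parameter $x$, which we call time. The minimum spanning tree changes at finitely many times, called \textit{breakpoints}. The standard upper bound on their number comes from Dey's work on $k$-sets \cite{Dey}:

\begin{theorem}{\bf (Dey)} \label{th:Dey}
The minimum spanning tree of a parametric graph with $n$ vertices and $m$ edges has $O(mn^{1/3})$ breakpoints.
\end{theorem}

The strongest lower bound that we know of \cite{Epp23} is much smaller.

\begin{theorem}{\bf (Eppstein)} \label{th:Epp}
There are parametric graphs with $n$ vertices and $m$ edges whose minimum spanning tree has $\Omega(m\log n)$ breakpoints.
\end{theorem}

The problem goes back to Gusfield \cite{Gus}, who proved the upper bound $O(m\sqrt n)$. The number of breakpoints is also the output size of algorithms for parametric and kinetic spanning trees \cite{AEGH}. Theorem \ref{th:Dey} holds for every matroid of rank $n$ on $m$ elements, and Eppstein \cite{Epp98} used point-line configurations with many incidences to show that it is tight in that generality. For graphs, the same paper obtained only $\Omega(m\alpha(n))$, where $\alpha$ is the inverse Ackermann function, and this stood until Theorem \ref{th:Epp}. For uniform matroids, T\'oth's point sets with many $k$-sets \cite{Toth} gain a factor $2^{\Omega(\sqrt{\log n})}$ over the linear bound, but these matroids do not come from graphs. Thus it remained open whether the answer for graphs is $mn^{o(1)}$.

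\parag{Our constructions.}
We show that it is not.

\begin{theorem} \label{th:main}
For every large enough $n$ and every $3n\le m\le\binom n2$, there is a connected simple parametric graph with $n$ vertices and $m$ edges whose minimum spanning tree has
\[ \Omega\big(mn^{1/100}\big) \]
breakpoints.
\end{theorem}

We have not optimized the exponent, and we do not determine its true value.

Our second construction has a smaller gain but uses only series-parallel graphs. These are planar and have treewidth at most two, and the previous bound for both classes was $\Omega(n\log n)$ \cite{Epp23}. The \textit{bottleneck function} of two vertices $s,t$ assigns to each time the minimum, over all paths from $s$ to $t$, of the largest weight on the path. We write
\[ \delta(n)=2^{-6\sqrt{\log\log n}}, \qquad\text{so that}\qquad n^{\delta(n)}=2^{(\log n)^{1-o(1)}}. \]

\begin{theorem} \label{th:sp}
For every large enough $n$, there is a simple series-parallel parametric graph with at most $n$ edges in which the minimum spanning tree and the bottleneck function of the two terminals both have $\Omega(n^{1+\delta(n)})$ breakpoints.
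\end{theorem}

Both theorems are proved in Section \ref{sec:construction}. One lemma for the second borrows a box in $\ZZ[\sqrt2]$ from the sharp Szemer\'edi--Trotter examples of Guth and Silier \cite{GS}. A box in a ring such as $\ZZ[\sqrt2]$ grows only slightly under multiplication by a small element, so it yields a point set with small projections in many directions at once. We translate a parametric graph by every point of such a set. Many of the translated weight functions then coincide, and a single edge can serve many translates.

For Theorem \ref{th:main} the ring $\ZZ$ suffices, as in the example of Elekes \cite{Elekes}. For Theorem \ref{th:sp} the translates must also occur at distinct times, and we arrange this by multiplying a box in $\ZZ[\sqrt2]$ by a unit.

Two further ingredients have earlier sources. Steep weight functions that act as on-off switches appear in \cite{Epp98}. The network in Lemma \ref{le:network}, where one horizontal line cuts many V-shapes and doubles their corners, is modeled on the doubling step of \cite{Toth}.

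\parag{Application to bottleneck paths.}
Envelopes of segments give bottleneck functions with $\Omega(m\alpha(n))$ breakpoints. The construction behind Theorem \ref{th:Epp} does not improve on this, and Eppstein \cite{Epp23} asked whether an improvement is possible. Theorem \ref{th:sp} gives one.

\begin{corollary} \label{co:bottleneck}
For every large enough $n$ and every $3n\le m\le\binom n2$, there is a simple parametric graph with $n$ vertices and $m$ edges in which some bottleneck function has $\Omega(mn^{\delta(n)})$ breakpoints.
\end{corollary}

\parag{Application to the spanning tree polytope.}
The \textit{spanning tree polytope} of a graph is the convex hull of the indicator vectors of its spanning trees. Its planar projections describe the trade-offs between two linear costs.

\begin{corollary} \label{co:shadow}
The spanning tree polytope of $K_n$ has a linear image in $\RR^2$ with $\Omega(n^{2.01})$ vertices.
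\end{corollary}

\section{Background} \label{sec:background}

We collect here our conventions, two reductions, and the one external theorem that the proofs need.

\textbf{Notation.} The constants implied by $O(\cdot)$ and $\Omega(\cdot)$ are absolute, and logarithms are in base $2$. Unless stated otherwise, graphs may be disconnected and may have parallel edges. We write $g(x)$ for the weight of the edge $g$ at time $x$.

\textbf{Flips.} Many events in our graphs happen simultaneously, so we count them in a way that survives perturbation. An edge $g=uv$ is \textit{forced} at time $x$ if no path from $u$ to $v$ avoids $g$ and has all weights at most $g(x)$. It is \textit{excluded} if some path from $u$ to $v$ has all weights less than $g(x)$. A \textit{flip} is a pair $(g,I)$, where $I$ is a closed interval and $g$ is forced at one endpoint of $I$ and excluded at the other. The \textit{test points} of the flip are the points $(x,g(x))$ for the two endpoints $x$. A graph \textit{has $h$ flips} if we can choose $h$ flips so that those on the same edge have disjoint intervals. These definitions make sense for arbitrary weight functions.

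\begin{lemma} \label{le:flips}
If a connected parametric graph has $h$ flips, then after a small generic perturbation of the weights its minimum spanning tree has at least $h/2$ breakpoints.
\end{lemma}

\begin{proof}
Being forced and being excluded are open conditions, so the flips persist. After the perturbation, at most one pair of weights is equal at any time. Hence each breakpoint exchanges one edge for one other. A forced edge lies in every minimum spanning tree and an excluded edge lies in none. So for each flip $(g,I)$, the edge $g$ takes part in an exchange during $I$. Each exchange is counted at most twice.
\end{proof}

The next lemma passes from sparse graphs to dense simple graphs. The construction is due to Eppstein \cite{Epp23}, and we prove the form that we need.

\begin{lemma} \label{le:packing}
Let $n$ be large, let $3n\le m\le\binom n2$, and let $k=\lfloor m/(3n)\rfloor$. For every parametric graph $G$ with at most $n/5$ edges, there is a connected simple parametric graph $G^*$ with $n$ vertices and $m$ edges such that the following hold. If $G$ has $h$ flips, then $G^*$ has $kh$ flips. If a bottleneck function of $G$ has $h$ breakpoints, then a bottleneck function of $G^*$ has at least $kh$.
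\end{lemma}

\begin{proof}
Let $M=\lfloor n/5\rfloor\ge k$. Delete the isolated vertices of $G$ and label its edges by distinct residues modulo $M$. Choose $T\ge1$ so that the flips and breakpoints in question lie in $(-T,T)$. Choose $\Lambda$ larger than the absolute values of all weights on $[-T,T]$. For $0\le j<k$, consider the linear function $t_j(x)=\Lambda\big((x-4Tj)^2-x^2\big)$.

Add a vertex $b_i$ for each residue $i$. Replace each edge $g=uv$ by two new vertices $a_g,c_g$ and the following edges:
\begin{itemize}
\item $ua_g$ and $c_gv$, with a very negative constant weight;
\item for each $j$, the edge $a_gb_{g+j}$ with weight $t_j(x)+g(x-4Tj)$, and the edge $b_{g+j}c_g$ with weight $t_j(x)-\Lambda$.
\end{itemize}
This graph is simple, with at most $5M\le n$ vertices and at most $4kM\le m-n$ edges. Add vertices and very heavy edges to obtain a connected simple graph $G^*$ of the required size.

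When $|x-4Tj|\le T$, every edge with an index $j'\ne j$ and $|j'-j|=d$ has weight at least
\[ t_j(x)+\Lambda T^2\big((4d-1)^2-1\big)-(4d+1)\Lambda>t_j(x)+\Lambda. \]
The edges with index $j$ have weight less than $t_j(x)+\Lambda$. Together with the very negative edges they form a subdivision of $G$, in which the heaviest edge on the path replacing $g$ has weight $t_j(x)+g(x-4Tj)$. Hence the flips and the bottleneck breakpoints of $G$ reappear in each of these $k$ disjoint intervals.
\end{proof}

The proof of Theorem \ref{th:sp} starts from the following result \cite{WS}.

\begin{theorem}{\bf (Wiernik and Sharir)} \label{th:WS}
There are sets of $N$ non-vertical, pairwise non-overlapping segments in $\RR^2$ whose upper envelope has $\Omega(N\alpha(N))$ pieces.
\end{theorem}

We use only that $\alpha(N)\to\infty$.

\section{New constructions} \label{sec:construction}

This section contains the proofs of Theorems \ref{th:main} and \ref{th:sp}. We restate each theorem before proving it.
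\vspace{2mm}

\noindent{\bf Theorem \ref{th:main}.}\\
\emph{For every large enough $n$ and every $3n\le m\le\binom n2$, there is a connected simple parametric graph with $n$ vertices and $m$ edges whose minimum spanning tree has $\Omega(mn^{1/100})$ breakpoints.}

\begin{proof}
We describe a step that multiplies the size of a graph by a constant and its number of flips by a larger constant. Fix $N=2^7$. At \textit{depth} $d\ge0$ we use the parameters
\[ T=(8N^3)^d,\qquad S=32N^3(256N^3)^d,\qquad Y=(2^{11}N^6)^d,\qquad H=ST. \]
Primes denote the values at depth $d+1$. Thus
\begin{equation} \label{eq:parameters}
T'=8N^3T,\qquad Y'=64N^3H,\qquad S'T=4Y',\qquad H'\ge2Y'.
\end{equation}

A \textit{system of depth $d$} is a weighted graph with two kinds of edges:
\begin{itemize}
\item \textit{lines}, with weight $ax+b$, where $a,b\in\ZZ$ and $|a|\le S$;
\item \textit{switches}, with weight $\max(b-Sx,\,c+Sx)$, where $b,c\in\ZZ$.
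\end{itemize}
The edges must be partitioned into \textit{blocks}. A block consists of $Y$ edges of the same kind, with weights $f,f+1,\dots,f+Y-1$ for some function $f$. In a system we count only flips that are on lines and have their test points in $[-T,T]\times[-H,H]$.

Let $G$ be a system of depth $d$ with $\kappa$ blocks of switches, $\lambda$ blocks of lines, and $h$ flips. We build a system $G'$ of depth $d+1$, whose time variable we denote by $X$.

\parag{Windows.}
For $p,q,r\in\{0,\dots,N-1\}$, let
\[ x_{pqr}=8T(N^2p+Nq+r),\qquad y_{pq}=16H(N^2p-Nq). \]
The points $(x_{pqr},y_{pq})$ form a generalized arithmetic progression whose three generators have slopes $2S$, $-2S$ and $0$. A \textit{window} is a tuple $\omega=(p,q,r,\sigma)$ with $\sigma=\pm1$. Its center is $\xi_\omega=x_{pqr}-2\sigma T$, and it occupies the times $[\xi_\omega-T,\xi_\omega+T]$. There are $2N^3$ windows. They lie in $[-T',T']$, and consecutive centers are $4T$ apart.

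During each window, $G'$ will imitate $D=Y'/Y$ disjoint copies of $G$. For $0\le i<D$, the $i$th copy is placed by the map
\begin{equation} \label{eq:phi}
\phi_{\omega,i}(x,y)=\big(\xi_\omega+\sigma x,\;\; y-Sx+y_{pq}+iY\big).
\end{equation}
For each vertex $u$ of $G$ we create vertices $u_0,\dots,u_{D-1}$, which are used by all the windows. If an edge $g$ has weight $f+t$, where $f$ is the lowest weight in its block, then the \textit{offset} of $(g,i)$ is $j=t+iY$. As $g$ ranges over a block and $i$ varies, the offset takes each value $0,\dots,Y'-1$ exactly once.

\parag{Gates.}
Let $W$ be a set of consecutive windows, with first center $\xi_1$ and last center $\xi_2$. A \textit{gate for $W$} with offset $j$ is an edge of weight
\[ S'\max(\xi_1-2T-X,\;X-\xi_2-2T)+j. \]
It is a switch of depth $d+1$. By \eqref{eq:parameters}, its weight is at most $-3Y'$ during the windows in $W$, and we then call it \textit{on}. During every other window its weight is at least $4Y'$, and we call it \textit{off}. We use gates for a single window, for all windows with a given $(p,q)$, and for all windows with a given $p$.

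\parag{Replacing the lines.}
Consider a block of lines with lowest weight $ax+b$. For each $\sigma=\pm1$, create a \textit{pool} of $2Y'$ disjoint edges on new vertices. They have slope $\sigma(a-S)$, and their intercepts are the integers in $[b-Y'/2,\,b+3Y'/2)$.

\begin{lemma} \label{le:pool}
For each line $g$ in the block, each $i$ and each window $\omega$, the map $\phi_{\omega,i}$ takes the graph of the weight of $g$ to that of a pool edge $e(g,i,\omega)$. For fixed $\omega$, distinct pairs $(g,i)$ give distinct pool edges.
\end{lemma}

\begin{proof}
Let $j$ be the offset of $(g,i)$. The image line has slope $\sigma(a-S)$ and intercept
\[ b+j+\big(y_{pq}-\sigma(a-S)\xi_\omega\big). \]
The term in parentheses is an integer of absolute value at most $16N^3H+2ST'=Y'/2$. So the intercept is in the range of the pool. For fixed $\omega$ it determines $j$, and hence $(g,i)$.
\end{proof}

This is where we use small projections. For every slope occurring in $G$, the $N^3Y'$ images with a given $\sigma$ fall on only $2Y'$ lines.

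For each line $g=uv$, each $i$ and each $\omega$, join $u_i$ to one end of $e(g,i,\omega)$ and $v_i$ to the other end. Both new edges are gates for $\{\omega\}$, with the offset of $(g,i)$.

\parag{Replacing the switches.}
Let $g=uv$ belong to a block of switches with lowest weight $\max(b-Sx,\,c+Sx)$, and let $j$ be the offset of $(g,i)$. Define
\begin{align*}
A_{pr}(X)&=b+j-4H+y_{pq}-2S(X-x_{pqr}),\\
B_{pq}(X)&=c+j+y_{pq},\\
C_{qr}(X)&=b+j-4H+y_{pq}+2S(X-x_{pqr}).
\end{align*}
The first function does not depend on $q$ and the third does not depend on $p$, because
\[ y_{pq}+2Sx_{pqr}=16H(2N^2p+r),\qquad y_{pq}-2Sx_{pqr}=-16H(2Nq+r). \]
We form the following two-terminal networks, in which all gates have offset $j$.
\begin{itemize}
\item $\mathcal A_r$ has one parallel branch for each $p$. The branch is a line $A_{pr}$ in series with a gate for $p$.
\item $\mathcal B$ has one parallel branch for each $(p,q)$. The branch is a line $B_{pq}$ in series with a gate for $(p,q)$.
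\item $\mathcal C_r$ has one parallel branch for each $q$. The branch is a line $C_{qr}$ in series with a bundle of $N$ parallel gates, one for each of $(0,q),\dots,(N-1,q)$.
\end{itemize}
For each $r$, put $\mathcal A_r$ and $\mathcal C_r$ in series. Put these $N$ networks in parallel, and put the result in series with $\mathcal B$. Insert this network between $u_i$ and $v_i$, with new internal vertices. It has $3N^2$ lines and $N^3+2N^2$ gates. Doing this for every switch $g$ and every $i$ completes the definition of $G'$.

\begin{lemma} \label{le:network}
Let $\omega=(p,q,r,\sigma)$, let $|x|\le T$, and let $X=\xi_\omega+\sigma x$. In the network for $(g,i)$, delete the gates that are off and contract those that are on. Then the bottleneck value between $u_i$ and $v_i$ at time $X$ is $g(x)-Sx+y_{pq}+iY$.
\end{lemma}

\begin{proof}
The bottleneck value is
\[ \max\Big(B_{pq}(X),\ \min_{r'}\max\big(A_{pr'}(X),C_{qr'}(X)\big)\Big), \]
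and the inner maximum equals $b+j-4H+y_{pq}+2S|X-x_{pqr'}|$. We have $|X-x_{pqr}|=2T-x\le3T$, while $|X-x_{pqr'}|\ge5T$ for $r'\ne r$. So the minimum is attained at $r'=r$, and the value is
\[ \max(c,\,b-2Sx)+j+y_{pq}=g(x)-Sx+y_{pq}+iY. \qedhere \]
\end{proof}

\begin{lemma} \label{le:step}
The graph $G'$ is a system of depth $d+1$ with $2N^3Dh$ flips. Its numbers of blocks of switches and of lines are
\[ \kappa'=(N^3+2N^2)\kappa+4N^3\lambda,\qquad \lambda'=3N^2\kappa+4\lambda. \]
\end{lemma}

\begin{proof}
All lines of $G'$ have integer coefficients and slopes of absolute value at most $2S\le S'$. A block of switches of $G$ gives $Y'$ networks that differ only by adding the offset to every weight. It therefore gives $3N^2$ blocks of lines and $N^3+2N^2$ blocks of switches. A block of lines of $G$ gives two pools of two blocks each, and two blocks of gates for each window. This proves the formulas.

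Let $(x,y)$ be a test point of a flip on the line $g$. Fix $\omega$ and $i$, and let $(X,y^*)=\phi_{\omega,i}(x,y)$. Then $y^*$ is the weight of $e(g,i,\omega)$ at time $X$. Also $|X|\le T'$ and
\[ |y^*|\le2H+16N^3H+Y'<2Y'\le H'. \]
So the gates that are on are lighter than $y^*$, and the gates that are off are heavier. To decide whether $e(g,i,\omega)$ is forced or excluded at time $X$, we may therefore contract the former and delete the latter.

By Lemma \ref{le:pool}, each pool edge is then either isolated or attached for exactly one pair consisting of a line of $G$ and a copy. Hence the $D$ copies are disjoint. The $i$th copy is obtained from $G$ by replacing each line with a pool edge and each switch with a network. By Lemmas \ref{le:pool} and \ref{le:network}, the replacement of any edge $f$ of $G$ has bottleneck value $f(x)+(y^*-y)$. It follows that $e(g,i,\omega)$ is forced at time $X$ exactly when $g$ is forced at time $x$, and likewise for being excluded.

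So each flip $(g,I)$ gives a flip $\big(e(g,i,\omega),\,\xi_\omega+\sigma I\big)$ for every $i$ and $\omega$. Consider two of these on the same pool edge. If they come from different windows, their intervals are disjoint. If they come from the same window, they have the same $(g,i)$, so their intervals are again disjoint.
\end{proof}

By Lemma \ref{le:step},
\[ \kappa'+4\lambda'=(N^3+14N^2)\kappa+(4N^3+16)\lambda\le(N^3+14N^2)(\kappa+4\lambda). \]
Since $N^3D=2^{11}N^9=2^{74}$, each step multiplies $(\kappa+4\lambda)Y$ by at most $2^{74}(1+14/128)<2^{74.2}$. It multiplies the number of flips by $2^{75}$.

At depth $0$ we take two parallel lines with weights $x$ and $-x$. This system has $\kappa=0$, $\lambda=2$, and a flip on the interval $[-1,1]$. After $d$ steps, replace each switch by its two linear functions in series, which preserves the flips. We obtain a parametric graph with at most $16\cdot2^{74.2d}$ edges and with $2^{75d}$ flips.

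Take the largest $d$ with $16\cdot2^{74.2d}\le n/5$. Since $75/74.2>1.01$, there are $\Omega(n^{1.01})$ flips. Lemmas \ref{le:packing} and \ref{le:flips} now give $\Omega(mn^{1/100})$ breakpoints.
\end{proof}

\noindent{\bf Theorem \ref{th:sp}.}\\
\emph{For every large enough $n$, there is a simple series-parallel parametric graph with at most $n$ edges in which the minimum spanning tree and the bottleneck function of the two terminals both have $\Omega(n^{1+\delta(n)})$ breakpoints.}

\begin{proof}
We work with Boolean formulas in half-planes, since these allow arbitrary affine changes of coordinates. We convert to a graph at the end.

A \textit{formula} is built with $\wedge$ and $\vee$ from \textit{leaves} $[\ip vz>c]$. Here $z\in\RR^2$ is the variable, $c\in\RR$ is the \textit{threshold}, and the \textit{normal} $v\neq0$ has non-negative integer entries. Each occurrence of a leaf is counted separately and treated as a separate Boolean variable. At a given point $z$, a leaf is \textit{undecided} if $\ip vz=c$, and otherwise it is true or false.

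The point $z$ is a \textit{corner} if substituting the values of the decided leaves reduces the formula, as a Boolean function, to the conjunction of two undecided leaves with independent normals. A \textit{$(K,M)$-formula} has at most $M$ leaves, at least $K$ times as many corners as leaves, and normals with entries at most $M$.

A \textit{quadrant} is a formula $Q(a,b)=[z_1>a]\wedge[z_2>b]$. A planar set is an \textit{antichain} if $(z_1-z_1')(z_2-z_2')<0$ for any two distinct points $z,z'$ in it.

\begin{lemma} \label{le:base}
There is an $(8,M)$-formula for some $M$.
\end{lemma}

\begin{proof}
Take $N$ segments from Theorem \ref{th:WS}. Perturb them so that their slopes are rational and no three of their lines are concurrent. This does not decrease the number of pieces. Only $O(N)$ transitions between pieces are due to endpoints. So for large $N$, the envelope has at least $24N$ vertices at which two segments cross and which are not vertically aligned with an endpoint.

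For each segment, take the disjunction of three upper half-planes. The first is bounded by the line of the segment. The second is bounded by a line of very large positive integer slope through the left endpoint, and the third by a line of very large negative integer slope through the right endpoint. In the conjunction of these $N$ clauses, each of the $24N$ vertices is a corner. Finally, use the coordinates $z=(y+Rx,\,y-Rx)$ for an integer $R$ exceeding all the absolute slopes. The normals become positive rational vectors, and we clear denominators.
\end{proof}

\begin{lemma} \label{le:ring}
For positive integers $M$ and $L$, there are an antichain $P\subset\ZZ^2$ of $L^2$ points and an invertible linear map $U$ with the following property. For every $v\in\{0,\dots,M\}^2$, we have $Uv\in\{0,\dots,27ML\}^2$, and $z\mapsto\ip{Uv}z$ takes at most $2ML$ values on $P$.
\end{lemma}

\begin{proof}
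Identify a normal $v$ with $v_1+v_2\sqrt2$, and a point $z\in\ZZ^2$ with $z_2+z_1\sqrt2$. Then $\ip vz$ is the coefficient of $\sqrt2$ in the product $vz$. Let $u$ be a power of the unit $1+\sqrt2$ with $3L\le u<9L$. Let $U$ be multiplication by $u$, and let
\[ P=u^{-1}A,\qquad A=\{a+b\sqrt2:\ a,b\in\{0,\dots,L-1\}\}. \]
The difference of two distinct elements of $P$ is a nonzero element of $\ZZ[\sqrt2]$ of absolute value less than $1$. Its two coefficients must be nonzero and of opposite signs, so $P$ is an antichain. The coefficients of $uv$ are non-negative integers, so they are at most $uv\le27ML$. Finally, $(uv)P=vA$, and the coefficient of $\sqrt2$ in an element of $vA$ is an integer in $[0,2M(L-1)]$.
\end{proof}

\begin{lemma} \label{le:product}
Suppose that there are a $(K_1,M_1)$-formula and a $(K_2,M_2)$-formula, where the parameters are positive integers and $K_2$ is even. Then there is a $(K_1K_2/4,\ 2^9M_1^3K_2^2M_2)$-formula.
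\end{lemma}

\begin{proof}
Let the formulas be $F_1$ and $F_2$, with $n_1$ and $n_2$ leaves. Apply Lemma \ref{le:ring} with $M=M_1$ and $L=3M_1K_2$.

We first repeat $F_1$ at the points of $P$. By a linear change of coordinates, replace each normal $v$ of $F_1$ with $Uv$. Then scale the thresholds so that all corners lie in $(-\frac12,\frac12)^2$. Form $F$ by replacing each leaf $[\ip vz>c]$ of the resulting formula with
\[ \bigvee_{t\in\ip vP}\Big([\ip vz>c+t]\ \wedge\bigvee_{p\in P:\ \ip vp=t}Q\big(p_1-\tfrac12,\,p_2-\tfrac12\big)\Big). \]
Since $P$ is an antichain in $\ZZ^2$, only the quadrants indexed by $p$ are true in the open unit square centered at $p$. So $F$ reduces there to $F_1(z-p)$. Thus $F$ has at least $L^2K_1n_1$ corners at which the leaves of all these quadrants are decided. It consists of $L^2n_1$ quadrants and at most $2M_1Ln_1$ other leaves.

Next we repeat $F$ at the corners of $F_2$. By a change of coordinates, replace each normal $v$ of $F_2$ with $(2v_1+v_2,\,v_1+2v_2)$. The entries are now positive and at most $3M_2$, and the corners of $F_2$ form an antichain. Indeed, let $z$ be a corner and let $z'\ne z$ be at least as large in both coordinates. Every leaf that is true or undecided at $z$ is true at $z'$. So the formula reduces to a constant at $z'$, which is therefore not a corner.

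Color the leaves of $F_2$ red and blue at random. For some coloring there is a set $Z$ of exactly $K_2n_2/2$ corners whose two defining leaves have different colors. For $w\in Z$ with red leaf $[\ip vz>c]$ and blue leaf $[\ip{v'}z>c']$, define the invertible affine map
\[ \psi_w(z)=\varepsilon^{-1}\big(\ip vz-c,\ \ip{v'}z-c'\big). \]
Also choose a quadrant $R_w$ that is true near $w$ and has a false leaf near each other point of $Z$. Form $F'$ from $F$ as follows.
\begin{itemize}
\item Replace each of the $L^2n_1$ quadrants $Q(a,b)$ with a copy of $F_2$ in which the red thresholds are increased by $\varepsilon a$ and the blue thresholds by $\varepsilon b$.
\item Replace each other leaf $\ell$ with $\bigvee_{w\in Z}\big((\ell\circ\psi_w)\wedge R_w\big)$.
\end{itemize}

Let $z^0$ be one of the corners of $F$ found above, and let $z=\psi_w^{-1}(z^0)$. Then $z\to w$ as $\varepsilon\to0$. For small $\varepsilon>0$, the leaves of $F_2$ that are decided at $w$ keep their values at $z$, in every copy. So the copy replacing $Q(a,b)$ reduces to $Q(a,b)\circ\psi_w$. The replacement of $\ell$ reduces to $\ell\circ\psi_w$. Hence $z$ is a corner of $F'$.

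Therefore $F'$ has at least $L^2K_1K_2n_1n_2/2$ corners. Its number of leaves is at most
\[ L^2n_1n_2+3|Z|\cdot2M_1Ln_1=2L^2n_1n_2\le18M_1^3K_2^2M_2. \]
Its normals are non-negative integer vectors with entries at most $2\cdot27M_1L\cdot3M_2=486M_1^2K_2M_2$.
\end{proof}

The bound in Lemma \ref{le:product} is linear in $M_2$, which makes it efficient to iterate. For $k\ge1$, let $f(k)$ be the least value of $\log M$ over the integers $M$ for which there is a $(2^{k+2},M)$-formula. Lemma \ref{le:base} shows that $f(1)$ is finite, and Lemma \ref{le:product} gives
\[ f(k_1+k_2)\le3f(k_1)+f(k_2)+2k_2+13. \]
Taking $k_1=k$ and $k_2=k,2k,\dots,(q-1)k$, we get $f(qk)\le3qf(k)+14q^2k$. By induction on $j$,
\[ f(q^j)/q^j+7q\le3^j\big(f(1)+7q\big). \]
With $q=2^j$, this gives $f(2^{j^2})\le2^{j^2+3j}$ for all large $j$.

Given a large $n$, take the largest $j$ with $2^{j^2+3j}\le\frac12\log n$, and let $k=2^{j^2}$. Then $j\le\sqrt{\log\log n}$, and the maximality of $j$ gives
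\[ k>2^{-5j-5}\log n\ge\delta(n)\log n. \]
There is a formula $F$ with $n_0\le\sqrt n$ leaves and at least $2^kn_0$ corners, which we scale into $(-\frac12,\frac12)^2$. Consider the disjunction of the formulas $F(z_1-i,z_2+i)\wedge Q(i-\frac12,-i-\frac12)$ for $1\le i\le n/(6n_0)$. It has at most $n/2$ leaves and $\Omega(n^{1+\delta(n)})$ corners.

Now interchange $\wedge$ and $\vee$, and negate all thresholds. By De Morgan's laws, if $z$ was a corner, then at $-z$ the new formula reduces to the disjunction of two leaves with independent normals. Substitute $z=(y+x,\,y-x)$, so that each leaf reads $y>g(x)$ for a linear function $g$. Interpret a leaf as an edge of weight $g$, interpret $\wedge$ as series composition, and interpret $\vee$ as parallel composition. The formula then states that the terminals are joined by edges lighter than $y$.

Perturb the weights generically. Each corner gives a point $(x,y)$ such that exactly two edges have weight $y$ at time $x$, and each of them joins the components of the two terminals in the graph of lighter edges. Near $x$, the bottleneck function is the minimum of these two weights, and the minimum spanning tree contains only the lighter of the two edges. So $x$ is a breakpoint of both. These times are distinct, because the points lie on the graph of the bottleneck function. Putting a very light edge in series with each edge makes the graph simple, with at most $n$ edges.
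\end{proof}

\section{Applications} \label{sec:applications}

It remains to deduce the two corollaries, which we restate.
\vspace{2mm}

\noindent{\bf Corollary \ref{co:bottleneck}.}\\
\emph{For every large enough $n$ and every $3n\le m\le\binom n2$, there is a simple parametric graph with $n$ vertices and $m$ edges in which some bottleneck function has $\Omega(mn^{\delta(n)})$ breakpoints.}

\begin{proof}
Apply Theorem \ref{th:sp} with $\lfloor n/5\rfloor$ in place of $n$. Since $\delta$ is decreasing, the bottleneck function has $\Omega(n^{1+\delta(n)})$ breakpoints. Lemma \ref{le:packing} multiplies this number by $\Omega(m/n)$.
\end{proof}

\noindent{\bf Corollary \ref{co:shadow}.}\\
\emph{The spanning tree polytope of $K_n$ has a linear image in $\RR^2$ with $\Omega(n^{2.01})$ vertices.}

\begin{proof}
Take the generic weights $a_gx+b_g$ from the proof of Theorem \ref{th:main} with $m=\binom n2$. Map the indicator vector of a tree to $\big(\sum a_g,\sum b_g\big)$, where the sums are over its edges. Between consecutive breakpoints, one vertex of the image minimizes $(a,b)\mapsto ax+b$. At each breakpoint an edge is exchanged for one of smaller slope, so the first coordinate of this vertex strictly decreases. Hence these $\Omega(n^{2.01})$ vertices are distinct.
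\end{proof}

\end{document}
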